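# Mullins–Sekerka flows that obey the $t^{1/3}$ coarsening law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kohn and Otto proved that diffusive phase separation cannot coarsen faster than $t^{1/3}$, in a time-averaged sense. We prove that the three-dimensional Mullins–Sekerka flow attains this rate at every sufficiently small fixed volume fraction $\phi$. Our solutions have area density comparable to $\phi t^{-1/3}$ over an unbounded range of scales, so the bound is sharp in both $t$ and $\phi$. We also construct a homogeneous, isotropic random solution whose law is exactly self-similar. Finally, we show that the time average cannot be removed from the bound uniformly in $\phi$.

## 1. Introduction

Let $\Omega(t)\subset\mathbb R^3$ have indicator function $\chi$ and boundary $\Gamma(t)$. The Mullins–Sekerka flow is

$$\partial_t\chi=\Delta\mu\quad\text{in }\mathbb R^3,\qquad \mu=H\quad\text{on }\Gamma(t),\tag{1.1}$$

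where the mean curvature $H$ equals $1/R$ for a ball of radius $R$. The flow is invariant under the *similarities* $(x,t)\mapsto(aOx+x_0,a^3t)$, with $a>0$ and $O\in O(3)$. Since the work of Lifshitz, Slyozov and Wagner (LSW) [14, 21], large systems have been expected to coarsen in a statistically self-similar way, with length scale $t^{1/3}$.

For a periodic solution, write $\langle\cdot\rangle$ for the spatial average. Let $\phi=\langle\chi\rangle\le\frac12$, let $E$ be the area of $\Gamma$ per unit volume, and let

$$L=\langle|\nabla\psi|^2\rangle^{1/2},\qquad \Delta\psi=\chi-\phi .$$

### Known results

The best general result is the bound of Kohn and Otto [11], in the form for small volume fraction due to Conti, Niethammer and Otto [5]; see also [3]. It rests on the inequalities

$$EL\ge c\,\phi^{3/2},\qquad 2(L')^2\le -E',\tag{1.2}$$

and states that, with universal constants,

$$\frac1t\int_0^tE^2\ \ge\ c\,\big(\phi\,t^{-1/3}\big)^2\qquad\text{for }t\ge C\phi^{-3/2}L(0)^3 .\tag{1.3}$$

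No converse holds for all solutions, since an array of equal balls is stationary. To my knowledge it was open whether *any* solutions of (1.1) coarsen at this rate over an unbounded range of scales. The closest results are the following.

* Alikakos, Fusco and Karali [1, 2] analysed dilute systems of nearly spherical droplets. Niethammer [17] and Niethammer and Otto [18] derived LSW models by homogenization. These works do not follow an unbounded number of droplet generations at fixed $\phi$.
* For the mean-field LSW equation, self-similar solutions are explicit and bounds on coarsening rates are known [4, 7, 19].
* Eichenberg [8] constructed solutions with the expected rate for a one-dimensional lattice model.

Whether the Kohn–Otto bound holds pointwise in time is a further open question; see for example [20].

### New results

A *droplet solution* on a torus is a finite union of disjoint, nearly spherical $C^{3,1/2}$ bodies which solves (1.1) classically, except at finitely many times when some of the bodies shrink to points. Such solutions satisfy (1.2) and (1.3). We write $\asymp$ for two-sided bounds with universal constants, and put $\ell=(4\pi/(3\phi))^{1/3}$.

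**Theorem A (the rate is attained).** There is $\phi_0>0$ such that, for every $\phi\in(0,\phi_0)$ and every $N\ge1$, there is a droplet solution with volume fraction $\phi$ on the torus of side $2^N\ell$ with the following properties. It starts from $8^N$ balls with centres in $\ell\mathbb Z^3$ and radii in $[0.99,1.01]$. It consists of one droplet at a time $t_*\asymp8^N$. For all $t\in[0,t_*]$,

$$E(t)\asymp\phi\,(1+t)^{-1/3},\qquad L(t)\asymp\phi^{1/2}(1+t)^{1/3}.$$

**Theorem B (self-similar coarsening).** For every $\phi\in(0,\phi_0)$ there is a random solution of (1.1) on $\mathbb R^3\times(0,\infty)$ whose law is invariant under all similarities. Every realization has the following properties.

1. For every $t>0$, $\Omega(t)$ is a locally finite union of disjoint, nearly spherical $C^{3,1/2}$ bodies, and has volume fraction $\phi$.
2. In every cube of side at least $C(t/\phi)^{1/3}$, the area of $\Gamma(t)$ per unit volume is $\asymp\phi\,t^{-1/3}$.
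3. As $t\downarrow0$, $\chi(t)$ converges weakly to the constant $\phi$.

The expected area per unit volume is exactly $e_\phi t^{-1/3}$, with $e_\phi\asymp\phi$. Here (1.1) means that $\mu\in L^2_{\rm loc}(H^1_{\rm loc})$, the first equation holds in distributions, and the second holds in the trace sense for a.e. $t$.

**Theorem C (the time average is necessary).** For every $M$ and every sufficiently small $\phi$, depending on $M$, there is a droplet solution with $E(0)\le4\phi$ and $L(0)\le4\phi^{1/2}$ such that

$$E(t)\le5\,\phi\,t^{-1/2}\qquad\text{for some }t\ge M .$$

Thus the pointwise version $E(t)\ge c\phi t^{-1/3}$ of (1.3) is false for every universal $c>0$. The exponent $1/2$ is optimal, because (1.2) gives $E(t)\ge c\phi(1+t)^{-1/2}$ for such data.

Theorem C does not exclude a pointwise bound whose constant depends on $\phi$ in some other way. Our solutions are special, and we claim nothing about generic data.

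### Method

We use the main idea of Eichenberg [8]. In reversed time, vanishing becomes insertion, which can be prescribed, and ripening becomes a diffusion. One inserts particles, waits until their sizes equalize, and repeats at the next smaller scale. Time reversal was also used by Lazar and Pemantle [13] for a one-dimensional model.

Two new difficulties arise for (1.1).

First, the flow is ill posed backward in time. We therefore solve for the volumes backward and for the shapes and centres forward, and couple the two by a fixed point.

Second, each backward step leaves density fluctuations that later, shorter steps cannot diffuse away. These could accumulate, and would make $L(0)$ large. We cancel them by making each vanishing time depend on the local value of $\psi$.

## 2. A single droplet

Let $\|\cdot\|_k$ be the norm of $C^{k,1/2}(S^2)$. Let $X^k$ be the subspace orthogonal to the spherical harmonics of degrees $0$ and $1$. For small $u\in X^3$ put

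$$r=(1+u)\Big(\frac1{4\pi}\int_{S^2}(1+u)^3\Big)^{-1/3},\qquad B_u=\{a\omega:\ \omega\in S^2,\ 0\le a<r(\omega)\}.$$

A *droplet* is a set $\xi+RB_u$; its volume is $4\pi R^3/3$. Let $H_u(\omega)$ be the mean curvature of $\partial B_u$ at $r(\omega)\omega$, and let

$$S_uw(\omega)=\int_{S^2}\frac{w(\omega')\,d\omega'}{4\pi|r(\omega)\omega-r(\omega')\omega'|}.$$

We identify $w$ with the push-forward of $w\,d\omega$ to the boundary of the droplet. Its Newtonian potential on that boundary is $S_uw/R$.

We use two standard facts.

**(F1)** The map $u\mapsto S_u$ is real analytic near $0$, with values in the bounded operators $C^{0,1/2}\to C^{1,1/2}$ [12]. The operator $S_0$ is an isomorphism and acts on harmonics of degree $\nu$ by $1/(2\nu+1)$. The same holds for every Hölder exponent in $(0,1)$.

**(F2)** There is $q$ such that, for $m\in C_c^\infty((\frac14,4))$, the spherical harmonic multiplier $m(2^{-j}\nu)$ has norm at most $C\|m\|_{C^q}$ on $L^\infty(S^2)$. For a smooth dyadic partition $(\Pi_j)$ in $\nu$, the norm $\|u\|_k$ is equivalent to $\sup_j2^{j(k+1/2)}\|\Pi_ju\|_\infty$ [6, 16].

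For a moving droplet set $d\tau=dt/R^3$, $\gamma=R^2R'$ and $b=R^2\xi'$. The time derivative of its indicator function is

$$w=\gamma r^3+r^2\partial_\tau r+b\cdot(r^2\omega-r\nabla r),\qquad\int w=4\pi\gamma .\tag{2.1}$$

Given $\gamma$ and an external field $f\in C^3(\overline{B(0,2)})$, let $W(u,\gamma,f)$ be the solution of

$$S_uW+H_u-f(r\omega)=\text{const},\qquad\int W=4\pi\gamma .\tag{2.2}$$

It exists and is unique by (F1), since $\int S_u^{-1}1$ is close to $4\pi$.

The linear map $(\partial_\tau u,b)\mapsto w-\gamma r^3$ sends $X^0\times\mathbb R^3$ to the functions of mean zero. At $u=0$ it is the isomorphism $\partial_\tau u+b\cdot\omega$. Hence, for small $u$, the equation $w=W$ is equivalent to a system

$$\partial_\tau u=\mathcal N(u,\gamma,f),\qquad b=\mathcal B(u,\gamma,f),\tag{2.3}$$

whose right sides are affine in $(\gamma,f)$.

**Lemma 1.** For each $M$ there are $\varepsilon_0,C>0$ with the following property. Let $\gamma$ and $f$ be measurable on $[0,\tau_*)$, where $\tau_*\le\infty$, and suppose

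$$|\gamma|\le M,\qquad\int_{\tau_1}^{\tau_2}\gamma\le M+\tau_2-\tau_1\quad(\tau_1<\tau_2),\qquad\|f\|_{C^3}\le\varepsilon_0^2 .$$

Then (2.3) has a unique solution with $u(0)=0$ and $\sup\|u\|_3\le\varepsilon_0$. It satisfies

$$\|u\|_3+\|\partial_\tau u\|_0+|b|\le C\sup\|f\|_{C^3}.$$

*Proof.* Since $W(0,\gamma,0)=\gamma$, both $\mathcal N$ and $\mathcal B$ vanish at $(0,\gamma,0)$. We linearize there in the direction of a harmonic $u$ of degree $\nu\ge2$, as in [15].

The variation of $H_u$ is $\frac12(\nu-1)(\nu+2)u$. The identity $|r\omega-r'\omega'|^2=(r-r')^2+rr'|\omega-\omega'|^2$ shows that the variation of $S_u1$ is $-\frac12(u+S_0u)$. So the variation of $W$ is $((\nu+1)\gamma-\Lambda_\nu)u$, where

$$\Lambda_\nu=\tfrac12(\nu-1)(\nu+2)(2\nu+1).$$

By (2.1), the linearization $\mathcal L_\gamma$ of $\mathcal N$ is the multiplier $(\nu-2)\gamma-\Lambda_\nu$.

Its propagator over an interval of length $a$ is the multiplier $\exp((\nu-2)\int\gamma-\Lambda_\nu a)$. Suppose $2^j\ge C(M)$. Since $|\gamma|\le M$, this multiplier and its first $q$ derivatives in $2^{-j}\nu$ are $O(e^{-c8^ja})$ on the $j$-th dyadic block. For each of the finitely many remaining degrees, the integral condition on $\gamma$ bounds it by $Ce^{-a}$, because $\Lambda_\nu-(\nu-2)\ge1$. By (F2) and Duhamel's formula, the solution of $\partial_\tau u=\mathcal L_\gamma u+F$, $u(0)=0$, satisfies

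$$\sup\|u\|_3\le C\sup\|F\|_0 .$$

By (F1), the remainder $\mathcal N-\mathcal L_\gamma u$ has $X^0$ norm at most $C(\|u\|_3^2+\|f\|_{C^3})$. Its Lipschitz constant on $\{\|u\|_3\le\varepsilon_0\}$ is at most $C\varepsilon_0$. The contraction principle gives existence, uniqueness and the bound on $u$. The other bounds follow from (2.3). ∎

## 3. The field of a dilute lattice of droplets

Fix an integer $\lambda\ge2$. **In Sections 3–5, the constants $C$, $c$ and those implied by $O(\cdot)$ depend only on $\lambda$.** Put

$$\varepsilon=\ell^{-1/2},\qquad K=2\lambda,\qquad k^2=4\pi K/\ell^3,\qquad G_0=\frac1{4\pi|x|},\qquad G=e^{-k|x|}G_0,$$

and assume that $\varepsilon$ is small. The length $1/k$ is comparable to the screening length of [18].

For $z\in\ell\mathbb Z^3$ let $Q_z=z+[-\ell/2,\ell/2)^3$. The numbers $p(z)=k^2\int_{Q_z}G$ are positive and sum to $1$. We also write $p$ for convolution with them, and $\|\cdot\|$ for the supremum norm on the lattice.

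For $|z|>10\ell$, let $\operatorname{osc}(z)$ be the oscillation of $G$ on $z+[-2\ell,2\ell]^3$. Then

$$\sum_{|z|>10\ell}\operatorname{osc}(z)\le C\ell^{-2}\int|\nabla G|\le C\varepsilon,\qquad\sup_zp(z)\le C/\ell .\tag{3.1}$$

Hence the sum of $|p(z)-p(z')|$ over neighbouring pairs is $O(\varepsilon)$.

Call a lattice function *slow* if it is $O(1)$ and its differences between neighbours are $O(\varepsilon)$. Then $pa$ is slow whenever $a=O(1)$. If $a$ is slow, and $b=O(1)$ is $\lambda\ell\mathbb Z^3$-periodic with mean $\langle b\rangle$, summing over blocks of $\lambda^3$ sites gives

$$p(ab)=\langle b\rangle\,pa+O(\varepsilon).\tag{3.2}$$

**Lemma 2.** Let $F$ be continuous and periodic with respect to a sublattice of finite index in $\ell\mathbb Z^3$. Suppose $\Delta F=\sum_zm_z-q_0$, where $q_0$ is a constant and $m_z$ is a signed measure supported in $\overline{B(z,5\lambda)}$. Let $\bar F(z)$ be the average of $F$ on $Q_z$, let $\bar m(z)=m_z(\mathbb R^3)$, and suppose $|\bar F(z)|+|m_z|(\mathbb R^3)\le A$ for all $z$. Then

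$$|F+G_0*m_z-\bar F(z)|\le C\varepsilon A\quad\text{on }Q_z,$$

$$K(1-p)\bar F+\frac{p\bar m-q_0\ell^3}{4\pi}=O(\varepsilon A).$$

*Proof.* Let $A'=\max_z\sup_{Q_z}|F+G_0*m_z|$, which is finite. The average of $|F|$ on each cell is at most $A'+CA/\ell$. We evaluate the identity

$$F=k^2G*F-\sum_{z'}G*m_{z'}+q_0/k^2$$

at $x\in Q_z$.

If $x'\in Q_{z'}$ and $|z-z'|>10\ell$, then $4\pi KG(x-x')=p(z-z')+O(\operatorname{osc}(z-z'))$. The remaining cells contribute $O((A+A')/\ell)$, apart from the term $G*m_z$. For that term we use $|G-G_0|\le k$. By (3.1),

$$F+G_0*m_z=p\bar F(z)-\frac{p\bar m(z)}{4\pi K}+\frac{q_0}{k^2}+O(\varepsilon(A+A'))\quad\text{on }Q_z .$$

Averaging over $Q_z$ gives the same formula for $\bar F(z)$. Thus $A'\le A+C\varepsilon(A+A')$, so $A'\le2A$. Both claims follow. ∎

Call a periodic family of droplets $\Omega_z=\xi_z+R_zB_{u_z}$, $z\in\ell\mathbb Z^3$, *admissible* if

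$$|\xi_z-z|\le\lambda,\qquad\|u_z\|_3\le\varepsilon,\qquad0\le R_z\le K,\qquad R_z\ge\tfrac12\ \text{ for }z\in\lambda\ell\mathbb Z^3 .$$

Droplets with $R_z=0$ are absent. Let $\mu$ be the continuous periodic function that equals $H$ on the droplet boundaries and is harmonic elsewhere. Then $\Delta\mu=\sum w_z$, with $w_z\in C^{0,1/2}$ carried by $\partial\Omega_z$. Define

$$h(z)=\ell^{-3}\int_{Q_z}\mu,\qquad g_z=\frac1{4\pi}\int w_z,\qquad\mu_z=\mu+G_0*w_z,$$

$$f_z(y)=R_z\big(\mu_z(\xi_z+R_zy)-\mu_z(\xi_z)\big).$$

The function $\mu_z$ is harmonic in $Q_z$. The boundary condition reads

$$S_{u_z}w_z+H_{u_z}-f_z(r\omega)=R_z\mu_z(\xi_z).\tag{3.3}$$

In particular, $w_z=W(u_z,g_z,f_z)$.

**Lemma 3.** For an admissible family, $h$ is slow, $\|w_z\|_0\le C$ and $\|f_z\|_{C^3}\le C\varepsilon^3$. Moreover,

$$g_z=R_zh(z)-\mathbf 1_{R_z>0}+O(\varepsilon),\qquad K(1-p)h+pg=O(\varepsilon).\tag{3.4}$$

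*Proof.* Let $A=1+\max_z(|h(z)|+\int|w_z|)$. Lemma 2 gives $|\mu_z-h(z)|\le C\varepsilon A$ on $Q_z$. Interior estimates then give $\|f_z\|_{C^3}\le C\varepsilon A/\ell$. By (3.3) and (F1),

$$\|w_z-(R_zh(z)-1)\|_0\le C\varepsilon A\qquad\text{if }R_z>0 .$$

Therefore $A\le C(1+\|h\|)$. Together with Lemma 2, this proves (3.4) with errors $O(\varepsilon A)$. Combining its two equations,

$$Kh=p\big((K-R)h\big)+p\mathbf 1_{R>0}+O(\varepsilon A).$$

Here $K-R\ge0$, and $pR\ge\frac14\lambda^{-3}$ by (3.2). Thus

$$K\|h\|\le(K-\tfrac14\lambda^{-3})\|h\|+1+C\varepsilon(1+\|h\|).$$

So $A\le C$. The equation for $Kh$ also shows that $h$ is slow. ∎

## 4. The construction

### 4.1 The reference orbit

A dot denotes the derivative in a backward time $s$. We consider two types of droplet, with proportions $\theta_0=\lambda^{-3}$ and $\theta_1=1-\theta_0$. They have signed cubed radii $\bar v_i$ and radii $\rho_i=(\bar v_i)_+^{1/3}$. Put $\rho=\theta_0\rho_0+\theta_1\rho_1$.

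For $s\le0$ let $\bar v_0=\lambda^3$, $\bar v_1=3s$ and $\bar h=1/\lambda$. Type 1 is inserted at $s=0$. For $s>0$ we solve the LSW equations

$$\dot{\bar v}_i=3(1-\rho_i\bar h),\qquad\bar h=1/\rho .\tag{4.1}$$

The first equation also holds for $s<0$.

The system conserves $\theta_0\rho_0^3+\theta_1\rho_1^3=1$, so it reduces to a scalar equation for $\bar v_1$. The right side of that equation is continuous and positive on $[0,1)$, smooth on $(0,1]$, and zero at $1$. Hence $\bar v_1$ increases to $1$ and is comparable to $\min(s,1)$.

The conservation law and Jensen's inequality give $\lambda^{-2}\le\rho\le1$. Therefore

$$\rho_0^2\,\dot\rho_0\le1-\rho_0\qquad(s>0).\tag{4.2}$$

It follows that $\rho_0$, $\rho_1$ and $\bar h$ are all $1+O(e^{-cs})$.

### 4.2 Stages

Let $T$ be large, depending on $\lambda$. Set

$$s_0=T^{-6},\qquad\delta=T^{-8},\qquad\kappa=\frac{3\lambda}{\lambda-1},\qquad t_n=\frac{T+s_0}{\lambda^3-1}\,\lambda^{3n},$$

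and assume $\varepsilon\le T^{-10}$. We work on the torus of side $\lambda^N\ell$.

*Stage $n$*, for $0\le n<N$, is the interval $[t_n,t_{n+1}]$. It involves the sites $z\in\lambda^n\ell\mathbb Z^3$. Those in $\lambda^{n+1}\ell\mathbb Z^3$ have type 0. The others have type 1, and stage $n$ is their *last stage*. The site $0$ always has type 0.

In the *units of stage $n$*, lengths are divided by $\lambda^n$ and times by $\lambda^{3n}$. The potential $\mu$ is multiplied by $\lambda^n$, and $\psi$ is divided by $\lambda^{2n}$. The lattice is then $\ell\mathbb Z^3$. We use the backward time

$$s=\lambda^{-3n}(t_{n+1}-t)-s_0\in[-s_0,T],$$

and write $\bar v_z,\rho_z$ for the reference values of the type of $z$.

**Proposition 4.** Let $T\ge T_0(\lambda)$, $\varepsilon\le T^{-10}$ and $N\ge1$. There is a droplet solution on $[t_0,t_N]$ with volume fraction $\phi$ which starts from balls centred at the lattice sites. In the units of each stage it is admissible, its radii are $R_z=(v_z)_+^{1/3}$, and

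$$|v_z-\bar v_z|\le C\delta,\qquad\chi-\phi=\Delta\psi\quad\text{with}\quad|\psi|\le1+\tfrac12\max_zR_z^2 .$$

The proof occupies the rest of this section and the next.

### 4.3 Trial evolutions

Let $I_z$ be the union of the stages that involve $z$. In stage units put

$$\hat v_z(s)=\bar v_z(s)+(s-T+1)_+\,(1-\bar v_z(T)).$$

This changes $\bar v_z$ by $O(e^{-cT})$ and, in the original units, makes it continuous on $I_z$. Let $\beta(t)=t/t_0$, so that $\lambda^{3n}\le\beta\le\lambda^{3n+3}$ in stage $n$.

Let $\mathcal K$ be the set of families $(v_z,\xi_z,u_z)_z$ of functions on $I_z$ such that, in the original units:

* $|v_z-\hat v_z|\le T\delta\beta$ and $|v_z'|\le M_1$, where $M_1=M_1(\lambda)$ is chosen below;
* $v_z'\le-1$ on the *window* $|s|\le s_0$ of the last stage of $z$;
* $v_z(t_N)=\lambda^{3N}$ for $z=0$;
* $|\xi_z-z|\le\beta^{1/3}$, and $u_z\in X^3$ with $\|u_z\|_3\le\varepsilon$.

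We use the uniform topology for $v_z$ and $\xi_z$. For $u_z$ we use $L^1(I_z;C^3(S^2))$ if $z\ne0$, and $C(I_z;C^3(S^2))$ if $z=0$. Then $\mathcal K$ is a nonempty closed convex subset of a Banach space.

An element of $\mathcal K$ defines droplets with radii $R_z=(v_z)_+^{1/3}$. They are admissible in the units of each stage.

Since $T\delta\ll s_0$, each $v_z$ with $z\ne0$ has exactly one zero. It lies at a point $s_z$ of the window of its last stage. In the units of that stage,

$$v_z\ge c\min(s-s_z,1)\quad(s\ge s_z),\qquad\tfrac12\bar v_z\le v_z\le2\bar v_z\quad(s\ge s_0).\tag{4.3}$$

### 4.4 The fixed point

Given an element of $\mathcal K$, compute $\mu$, $g_z$ and $f_z$ for a.e. $t$ as in Section 3. Let $\psi(t_N)$ be the mean-zero solution of $\Delta\psi=\chi(t_N)-\phi$, and put

$$\psi(t)=\psi(t_N)-\int_t^{t_N}(\mu-\bar h),\tag{4.4}$$

where $\bar h$ is scaled like $\mu$. In stage units, let $\Psi(z,s)$ be the average of $\psi$ on $Q_z$. We define a new element of $\mathcal K$ as follows.

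**Volumes are solved backward.** Let $\tilde v_z'=3g_z$ where $v_z>0$, and $\tilde v_z'=-3$ elsewhere. For $z=0$ the final value is $\lambda^{3N}$. For $z\ne0$ it is given, in the units of the last stage, by the feedback rule

$$\tilde v_z(-s_0)=-3s_0+\kappa\,\Psi(z,-s_0).\tag{4.5}$$

The new $v_z$ is the pointwise median of $\hat v_z-T\delta\beta$, $\tilde v_z$ and $\hat v_z+T\delta\beta$.

**Shapes and centres are solved forward.** While the old $v_z$ is positive, solve (2.3) with

$$R=R_z,\qquad\gamma=v_z'/3,\qquad f=f_z,\qquad u(t_0)=0,\qquad\xi(t_0)=z .$$

Afterwards set $u=0$ and keep $\xi$ constant. These are the new $u_z$ and $\xi_z$.

**Lemma 5.** This map has a fixed point in $\mathcal K$.

*Proof. The map preserves $\mathcal K$.* By Lemma 3, in stage units,

$$\dot{\tilde v}_z=3(1-R_zh(z))+O(\varepsilon).\tag{4.6}$$

This is bounded independently of $M_1$. We choose $M_1$ larger than this bound and than the slopes of the two barriers. On the last window $R_z\le CT^{-2}$, so all three functions in the median have backward slope at least $1$. The median inherits both slope conditions.

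Next we check the hypotheses of Lemma 1. For times $t'<t''$ before the zero of $v_z$, monotonicity on the window and (4.3) give $v_z(t'')/v_z(t')\le Ct''/t'$. Hence

$$\int\gamma\,d\tau=\frac13\log\frac{v_z(t'')}{v_z(t')}\le C+\frac13\log\frac{t''}{t'},\qquad\int d\tau=\int_{t'}^{t''}\frac{dt}{v_z}\ge cT\log\frac{t''}{t'} .$$

So Lemma 1 applies with $M=M(\lambda)$, and gives $\|u\|_3+|b|\le C\varepsilon^3\le\varepsilon$.

By (4.3), the integral of $|\xi'|=|b|v_z^{-2/3}$ over stage $n$ is at most $C\varepsilon^3T\lambda^n$. Summing over stages gives $|\xi-z|\le\beta^{1/3}$.

*The image is relatively compact.* The new $v_z$ are uniformly Lipschitz. By (4.3), the new $\xi_z$ are uniformly Hölder continuous. The new $u_z$ are bounded in $X^3$ and satisfy $\|\partial_tu_z\|_0\le C/v_z$ before the zero of the old $v_z$. By interpolation they are equicontinuous in $C^3$ away from that zero. The Arzelà–Ascoli theorem gives compactness in the stated topologies.

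*The map is continuous.* Take a convergent sequence in $\mathcal K$. The zeros of the $v_z$ converge. Along a subsequence, for a.e. $t$, the surfaces converge in $C^{3,1/4}$. By Schauder estimates for the Dirichlet problem, $\mu(t)$, $g_z(t)$ and $f_z(t)$ converge. Lemmas 2 and 3 and dominated convergence then give convergence of $\Psi$ and $\tilde v_z$.

Any limit point of the new $(u_z,\xi_z)$ solves (2.3) for the limiting data, because (2.3) is affine in $\gamma$ and $\gamma$ converges weak-$*$. By the uniqueness in Lemma 1, this limit point is the image of the limit.

Schauder's fixed point theorem now applies. ∎

Fix such a fixed point. Suppose that $v_z=\tilde v_z$ for all $z$ on some interval $[t,t_N]$. There $\gamma=g_z$, so by (2.3) and (3.3) the time derivative of $\mathbf 1_{\Omega_z}$ is $W(u_z,g_z,f_z)=w_z$. Therefore

$$\partial_t\chi=\Delta\mu\qquad\text{and}\qquad\Delta\psi=\chi-\phi\qquad\text{on }[t,t_N].\tag{4.7}$$

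Between vanishing times the surfaces are continuous in time with values in $C^{3,1/4}$. Thus the velocities are continuous and the solution is classical.

It remains to show that the median never truncates $\tilde v_z$.

## 5. One stage in reversed time

The next lemma plays the role of the Key Lemma of [8]. We work in the units of stage $n$ and put $\eta_z=v_z-\bar v_z$.

**Lemma 6.** Suppose that $v=\tilde v$ in all later stages. Suppose also that, at $s=-s_0$,

$$\|\Psi\|\le\lambda^3\delta,\qquad|\eta_z|\le\lambda^3\delta\quad\text{for }z\text{ of type }0.\tag{5.1}$$

If $T\ge T_0(\lambda)$, then $v=\tilde v$ and $\|\eta\|+\|\Psi\|\le C\delta$ throughout stage $n$. Moreover, at $s=T$,

$$\|\Psi\|\le\delta,\qquad|v_z-1|\le\delta\quad\text{for all }z.\tag{5.2}$$

*Proof.* Write $\Psi_0=\Psi(\cdot,-s_0)$. By (5.1) and (4.5), every $\tilde v_z$ starts strictly between its barriers. Let $[-s_0,s_*]$ be the maximal subinterval of the stage on which all of them stay between their barriers. On this interval $v=\tilde v$ and (4.7) holds.

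We will prove that $\|\eta\|\le C\delta$ there. Since $C$ does not depend on $T$, the barriers are then not reached, and so $s_*=T$. Until then, all estimates refer to $s\le s_*$.

**Step 1: equations for the deviation.** Put

$$\zeta=h-\bar h,\qquad e_z=3(R_z-\rho_z)h(z),\qquad j_z=\mathbf 1_{v_z>0}-\mathbf 1_{\bar v_z>0},$$

$$J_s=\big(K-(K-\rho(s))p\big)^{-1}.$$

The Neumann series gives $\|J_s\|\le1/\rho\le\lambda^2$.

By (3.4),

$$g_z=e_z/3+\rho_z\zeta-j_z+(\rho_z\bar h-\mathbf 1_{\bar v_z>0})+O(\varepsilon).$$

The term in parentheses is $\lambda\ell\mathbb Z^3$-periodic with mean zero, and $\zeta$ is slow. Thus (3.2), (3.4), (4.4) and (4.6) give

$$\zeta=J_s\,p(j-e/3)+O(\varepsilon),\qquad\dot\eta_z=-e_z-3\rho_z\zeta+O(\varepsilon),\qquad\dot\Psi=-\zeta .\tag{5.3}$$

Membership in $\mathcal K$ gives $\|\eta\|\le CT\delta$. For all real $v$ and $\bar v\ne0$ we have $|v_+^{1/3}-\bar v_+^{1/3}|\le|v-\bar v||\bar v|^{-2/3}$. Hence

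$$\|R-\rho_z\|+\|e\|\le CT\delta\,(1+|s|^{-2/3}).\tag{5.4}$$

For $z$ of type 1, we have $v_z=3s+\kappa\Psi_0(z)$ up to its zero. So

$$s_z=-\kappa\Psi_0(z)/3,\tag{5.5}$$

and $j$ is supported in $|s|\le C\delta$.

These bounds give $\|\Psi\|\le CT^2\delta\le1$. We may therefore apply Lemma 2 to $\psi$ with $A\le C$, and obtain

$$3K(1-p)\Psi+p(R^3-1)=O(\varepsilon).\tag{5.6}$$

In particular, $\Psi$ is slow.

**Step 2: insertion.** On the window $|s|\le s_0$, (5.4) gives

$$\int\|e\|\,ds\le CT\delta s_0^{1/3}=C\delta/T .$$

By (5.3) it follows that $\int\|\zeta\|\,ds\le C\delta$ and $\|\eta\|+\|\Psi\|\le C\delta$ there. Hence $s_*>s_0$.

On the window we also have $\rho_1=O(T^{-2})$ and $J_s=J_0+O(T^{-2})$. By (5.5), $\int j_z\,ds=\kappa\Psi_0(z)/3$ for $z$ of type 1. Define

$$y=p(\eta\,\mathbf 1_{\text{type }1}).$$

Integrating (5.3) and using (3.2), we find that at $s=s_0$

$$\Psi=\Big(1-\frac{\kappa\theta_1}3J_0\,p\Big)\Psi_0+O(\delta/T),\qquad y=\kappa\theta_1\,p\Psi_0+O(\delta/T).\tag{5.7}$$

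**Step 3: linearization for $s\ge s_0$.** Here $j=0$. Put $a_i=\bar h/\rho_i^2\ge\lambda^{-2}$, and write $a_z$ for the value belonging to the type of $z$. Then

$$e_z-a_z\eta_z=3(R_z-\rho_z)\zeta+\bar h\big(3(R_z-\rho_z)-\eta_z/\rho_z^2\big).$$

By (4.3), (5.3), (5.4) and Taylor's formula, this is $O((T\delta)^2(1+s^{-5/3}))$. The integral of this bound over $[s_0,T]$ is $O(\delta/T^2)$. Also $T\varepsilon\le\delta/T$.

Write "err" for any term whose supremum norm has integral $O(\delta/T)$ over $[s_0,s_*]$. By (5.6) and (3.2), $p\eta=-3K(1-p)\Psi+O(\varepsilon)$. So (5.3) becomes

$$\begin{aligned}
\zeta&=J_s\big[a_0K(1-p)\Psi+\tfrac13(a_0-a_1)y\big]+\text{err},\\
\dot\Psi&=-\zeta,\\
\dot y&=-a_1y-3\theta_1\rho_1\,p\zeta+\text{err},
\end{aligned}\tag{5.8}$$

together with

$$\dot\eta_z=-a_z\eta_z-3\rho_z\zeta+\text{err}.\tag{5.9}$$

Let $\mathcal A$ be the Banach algebra of power series $\sum c_mp^m$ in an indeterminate $p$, with norm $\sum|c_m|$. Substituting the convolution operator for $p$ does not increase norms. Without its error terms, (5.8) is a linear system for $(\Psi,y)$ with coefficients in $\mathcal A$. **This system depends only on $\lambda$.**

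As $s\to\infty$, it tends to

$$\dot\Psi=-(1-P)\Psi,\qquad\dot y=-y-3\theta_1p(1-P)\Psi,\qquad P=\frac p{K-(K-1)p}.$$

The series $P$ has nonnegative coefficients with sum $1$. Thus $\|e^{-s(1-P)}\|_{\mathcal A}=1$, and the limiting system generates a bounded semigroup.

The coefficients of (5.8) differ from their limits by $O(s^{-2/3}e^{-cs})$, which is integrable on $(0,\infty)$. By Gronwall's lemma, the propagator of (5.8) from $s'$ to $s$ is bounded uniformly in $0\le s'\le s$.

Let $(\Phi_s,Y_s)\in\mathcal A^2$ solve the error-free system with

$$\Phi_0=1-\frac{\kappa\theta_1}3J_0\,p,\qquad Y_0=\kappa\theta_1p .$$

It changes by $O(T^{-2})$ on $[0,s_0]$. By (5.7) and Duhamel's formula,

$$\Psi(s)=\Phi_s\Psi_0+O(\delta/T),\qquad y(s)=Y_s\Psi_0+O(\delta/T).\tag{5.10}$$

Thus $\|\Psi\|+\|y\|\le C\delta$, and $\|\zeta\|\le C\delta(1+s^{-2/3})+\text{err}$. Since $a_z\ge\lambda^{-2}$, (5.9) gives $\|\eta\|\le C\delta$. This proves $s_*=T$.

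**Step 4: the feedback makes $\Phi_s$ tend to zero.** First evaluate the error-free system at $p=1$, where $J_s=1/\rho$. Differentiating (4.1), and using $\theta_0\dot{\bar v}_0+\theta_1\dot{\bar v}_1=0$, gives

$$\dot{\bar h}=\frac{(a_0-a_1)\,\theta_1\dot{\bar v}_1}{3\rho},\qquad\ddot{\bar v}_1=-a_1\dot{\bar v}_1-3\rho_1\dot{\bar h}.$$

Since $\dot{\bar v}_1(0)=3$, the solution at $p=1$ satisfies

$$Y_s(1)=\frac{\kappa\theta_1}3\dot{\bar v}_1,\qquad\dot\Phi_s(1)=-\frac\kappa3\dot{\bar h}.$$

Now $\bar h(0+)=\lambda^2$ and $\theta_1J_0(1)=\lambda^2-1/\lambda$. Therefore

$$\Phi_s(1)=1-\frac\kappa3\Big(\bar h(s)-\frac1\lambda\Big)\ \longrightarrow\ 1-\frac\kappa3\Big(1-\frac1\lambda\Big)=0,\tag{5.11}$$

by the choice of $\kappa$.

Next let $\pi_m=e^{-s}s^m/m!$ and $\pi_{-1}=0$. This sequence is unimodal, so as $s\to\infty$,

$$\|(1-P)e^{-s(1-P)}\|_{\mathcal A}\le\sum_{m\ge0}|\pi_m-\pi_{m-1}|=2\max_m\pi_m\to0 .$$

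For any $\Phi\in\mathcal A$, polynomial approximation shows that $\Phi-\Phi(1)$ lies in the closure of $(1-p)\mathcal A=(1-P)\mathcal A$. Hence

$$\limsup_{s\to\infty}\|e^{-s(1-P)}\Phi\|_{\mathcal A}\le|\Phi(1)| .$$

For $s\ge s'\ge1$, Duhamel's formula gives $\Phi_s=e^{-(s-s')(1-P)}\Phi_{s'}+O(e^{-cs'})$. Let $s\to\infty$ and then $s'\to\infty$. By (5.11), $\|\Phi_s\|_{\mathcal A}\to0$.

It now follows from (5.10) that $\|\Psi\|=o(\delta)$ on $[T/2,T]$ as $T\to\infty$, uniformly in $\varepsilon$, $n$ and $N$. By (5.8), $\|\zeta\|\le o(\delta)+\text{err}$ on that interval. Then (5.9) gives $\|\eta(T)\|=o(\delta)$. Finally, $|\bar v_z(T)-1|\le Ce^{-cT}=o(\delta)$. This proves (5.2) for large $T$. ∎

*Proof of Proposition 4.* We use downward induction on $n$. At time $t_N$, in the units of a fictitious stage $N$, there is one site per period. It has $v=1$ and $\Psi=0$, so (5.2) holds.

Suppose (5.2) holds for stage $n+1$. In the units of that stage, Lemma 2 gives

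$$|\psi(t_{n+1})|\le\delta+C\varepsilon+G_0*\mathbf 1_{\Omega_z}\quad\text{on }Q_z .$$

So the average of $|\psi|$ over any cube of side $\ell/\lambda$ is at most $\delta+C\varepsilon\le2\delta$. Passing to the units of stage $n$ multiplies $\psi$ by $\lambda^2$ and $v$ by $\lambda^3$. This gives (5.1), and Lemma 6 gives (5.2) for stage $n$.

Thus $v=\tilde v$ everywhere, and (4.7) holds on $[t_0,t_N]$. The bound on $\psi$ follows from Lemma 2, from $\|\Psi\|\le C\delta$, and from the rearrangement inequality $G_0*\mathbf 1_{\Omega_z}\le R_z^2/2$. ∎

## 6. Proofs of the theorems

Consider a solution from Proposition 4. In stage units, with $\langle R^2\rangle$ the average over lattice sites,

$$E=3\phi\,(1+O(\varepsilon))\,\langle R^2\rangle,\qquad L^2=-\langle\psi(\chi-\phi)\rangle\le\phi\,(2+\max_zR_z^2).\tag{6.1}$$

### Proof of Theorem A

Take $\lambda=2$ and fix a large $T$. The condition $\varepsilon\le T^{-10}$ then holds for all $\phi$ below a universal $\phi_0$.

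In stage units all radii are at most $4$, and one site in eight has radius at least $1/2$. By (6.1), in the original units,

$$E\asymp\phi\,2^{-n},\qquad L\le C\phi^{1/2}2^n\qquad\text{in stage }n .$$

The lower bound on $L$ follows from (1.2). In stage $n$ we have $1+t-t_0\asymp8^n$, so it remains to shift time by $t_0$. The bound on the initial radii follows from (5.2). ∎

### Proof of Theorem B

Use the same solutions on $[t_0,t_N]$, without shifting time. They have the following properties, each invariant under similarities.

**(i)** $\Omega(t)$ is a union of droplets with $R\le Ct^{1/3}$ and $\|u\|_3\le\varepsilon$. Their centres are at least $\ell t^{1/3}/C$ apart. Every closed ball of radius $C\ell t^{1/3}$ contains the centre of a droplet with $R\ge t^{1/3}/C$.

**(ii)** $\chi(t)-\phi=\Delta\psi(t)$, with $|\psi(t)|\le Ct^{2/3}$.

**(iii)** For a ball $B$ of radius $a^{1/3}$, and $[a,2a]$ within the time interval,

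$$\operatorname*{ess\,sup}_{a\le t\le2a}|\partial_t\chi|(B)\le C_\phi,\qquad\int_a^{2a}\!\!\int_B\big(a^{-2/3}\mu^2+|\nabla\mu|^2\big)\le C_\phi\,a^{2/3}.$$

To verify (iii), work in stage units and recall that $\|w_z\|_0\le C$. The function $\mu_z$ is bounded and harmonic in a neighbourhood of $\overline{Q_z}$ of width $\ell/4$. Also $\int|\nabla G_0*w_z|^2\le C/R_z$, and $1/R_z$ is integrable in time by (4.3).

We decrease $\phi_0$ so that (i) forces the droplets to be separated. At a fixed time, the sets satisfying (i) then form a compact subset of $L^1_{\rm loc}$. Along a convergent sequence of such sets, each droplet either converges in $C^3$ or has radius tending to zero. So no area is lost in the limit.

Consider a sequence of similarity images of our solutions whose time intervals exhaust $(0,\infty)$. Such sequences exist because $t_N/t_0=8^N$. By (i), (iii) and Arzelà–Ascoli, a subsequence converges in $C((0,\infty);L^1_{\rm loc})$. We may assume that $\mu$ converges weakly in $L^2_{\rm loc}(H^1_{\rm loc})$.

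The limit satisfies (i), (ii) and $\partial_t\chi=\Delta\mu$. For smooth compactly supported vector fields $V$, the identity

$$\int\!\!\int_{\Gamma(t)}\operatorname{div}_\Gamma V\,dA\,dt=2\int\!\!\int_{\Omega(t)}\operatorname{div}(\mu V)\,dx\,dt$$

also passes to the limit. It says that $\mu=H$ on $\Gamma(t)$ for a.e. $t$. Thus the limit solves (1.1).

Property (i) gives the geometry and the area bounds in Theorem B. Testing (ii) against cutoff functions gives the volume fraction and the weak limit as $t\downarrow0$.

Let $\mathcal S$ be the set of all such limits. It is nonempty and invariant under similarities. By a diagonal argument it is compact. The similarity group acts continuously on $\mathcal S$. This group is amenable, since it has a solvable closed normal subgroup with compact quotient. An amenable group acting continuously on a compact space preserves a probability measure [10]. We take such a measure as the law of the random solution.

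By translation invariance, the expected area measure of $\Gamma(t)$ is a multiple of Lebesgue measure. By scale invariance, the multiple is $e_\phi t^{-1/3}$. By (i), $e_\phi\asymp\phi$. ∎

### Proof of Theorem C

Choose an integer $\lambda\ge2$ with $\lambda^2\ge M$. Apply Proposition 4 with $N=1$, a large $T>\lambda^2$, and any $\phi$ small enough that $\varepsilon\le T^{-10}$.

By (4.2), $\frac d{ds}\rho_0^2\le-1$ as long as $\rho_0\ge2$. Hence $\rho_0(\lambda^2)\le2$, and at $s=\lambda^2$ all radii are at most $3$.

Take this moment as the initial time. Volume conservation gives $\langle R^3\rangle=1$, so $\langle R^2\rangle\le1$. By (6.1), $E(0)\le4\phi$ and $L(0)^2\le11\phi$.

At time $t=\lambda^2+s_0$, only one site in $\lambda^3$ is occupied, by a droplet of radius $\lambda$. Therefore

$$E(t)\le4\phi/\lambda\le5\,\phi\,t^{-1/2}.\qquad∎$$

## References

Schauder estimates and Schauder's fixed point theorem are used as in [9].

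1. N. D. Alikakos, G. Fusco, Ostwald ripening for dilute systems under quasistationary dynamics, *Comm. Math. Phys.* 238 (2003).
2. N. D. Alikakos, G. Fusco, G. Karali, Continuum limits of particles interacting via diffusion, *Abstr. Appl. Anal.* 2004, 215–237.
3. E. Cinti, F. Otto, Interpolation inequalities in pattern formation, arXiv:1509.01189.
4. J. G. Conlon, Bounds on coarsening rates for the Lifschitz–Slyozov–Wagner equation, arXiv:0911.4935.
5. S. Conti, B. Niethammer, F. Otto, Coarsening rates in off-critical mixtures, *SIAM J. Math. Anal.* 37 (2006).
6. F. Dai, Y. Xu, *Approximation Theory and Harmonic Analysis on Spheres and Balls*, Springer, 2013.
7. S. Dai, R. L. Pego, Universal bounds on coarsening rates for mean-field models of phase transitions, *SIAM J. Math. Anal.* 37 (2005).
8. C. Eichenberg, Special solutions to a non-linear coarsening model with local interactions, arXiv:1803.02210.
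9. D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 1983.
10. F. P. Greenleaf, *Invariant Means on Topological Groups and Their Applications*, Van Nostrand, 1969.
11. R. V. Kohn, F. Otto, Upper bounds on coarsening rates, *Comm. Math. Phys.* 229 (2002), 375–395.
12. M. Lanza de Cristoforis, L. Rossi, Real analytic dependence of simple and double layer potentials upon perturbation of the support and of the density, *J. Integral Equations Appl.* 16 (2004).
13. E. A. Lazar, R. Pemantle, Coarsening in one dimension: invariant and asymptotic states, *Israel J. Math.* 221 (2017).
14. I. M. Lifshitz, V. V. Slyozov, The kinetics of precipitation from supersaturated solid solutions, *J. Phys. Chem. Solids* 19 (1961).
15. W. W. Mullins, R. F. Sekerka, Morphological stability of a particle growing by diffusion or heat flow, *J. Appl. Phys.* 34 (1963).
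16. F. Narcowich, P. Petrushev, J. Ward, Decomposition of Besov and Triebel–Lizorkin spaces on the sphere, *J. Funct. Anal.* 238 (2006).
17. B. Niethammer, Derivation of the LSW-theory for Ostwald ripening by homogenization methods, *Arch. Ration. Mech. Anal.* 147 (1999).
18. B. Niethammer, F. Otto, Ostwald ripening: the screening length revisited, *Calc. Var.* 13 (2001), 33–68.
19. B. Niethammer, J. J. L. Velázquez, Global stability and bounds for coarsening rates within the mean-field theory for domain coarsening, *Comm. Partial Differential Equations* 31 (2006).
20. L. Ó Náraigh, A. Gloster, A large-scale statistical study of the coarsening rate in models of Ostwald-Ripening, arXiv:1911.03386.
21. C. Wagner, Theorie der Alterung von Niederschlägen durch Umlösen, *Z. Elektrochem.* 65 (1961).
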